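\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\dimH}{\dim_H}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The exceptional set of the Teichm\"uller horocycle flow]{The Hausdorff dimension of the exceptional set of the Teichm\"uller horocycle flow}
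\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the points whose Teichm\"uller horocycle flow orbit does not equidistribute form a set of Hausdorff codimension exactly one in every $\mathrm{SL}(2,\R)$-invariant subvariety that has no rel or has rank one. This covers the minimal strata of Abelian differentials and the principal strata of quadratic differentials. In an arbitrary subvariety the codimension is at least $1/2$, whatever the spectral gap. The same lower bounds hold for the codimension of proper orbit closures.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Teichm\"uller horocycle flow does not obey Ratner's theorems. Chaika, Smillie, and Weiss \cite{CSW26} found orbit closures of fractional Hausdorff dimension, and orbits that equidistribute for no measure. Arana-Herrera \cite{AH21} showed that such behavior is confined to a small set. Let $\M$ be an $\mathrm{SL}(2,\R)$-invariant subvariety, that is, an $\mathrm{SL}(2,\R)$-orbit closure, of unit area Abelian or quadratic differentials. Let $\beta$ be its real dimension, $\mu$ its affine measure, and $E(\M)$ the set of points whose horocycle flow orbit does not equidistribute with respect to $\mu$. The set $E(\M)$ contains every proper closed invariant set, and the main result of \cite{AH21} is
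\[
\dimH E(\M) \leq \beta - \gamma/2,
\]
where $\gamma \in (0,1)$ is the polynomial mixing rate of the flow. This rate is governed by the spectral gap of $\M$, which can be arbitrarily small \cite[\S 1]{AG13}.

Surfaces with a horizontal saddle connection do not equidistribute, so the best conceivable bound is $\beta-1$. We reach it for two large classes of subvarieties. Recall that $\M$ has \emph{no rel} if its tangent space injects into absolute cohomology, and \emph{rank one} if the image of its tangent space has complex dimension two. The components of $\mathcal{H}(2g-2)$ have no rel. Neither do the components of strata of quadratic differentials whose singularities all have odd order, such as the principal strata.

\begin{theorem}
\label{theo:main}
Let $\M$ be a $\beta$-dimensional, $\mathrm{SL}(2,\R)$-invariant subvariety of Abelian or quadratic differentials.
\begin{enumerate}
\item If $\M$ has no rel or has rank one, then
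\[
\dimH E(\M) = \beta - 1.
\]
Moreover, $\beta-1$ is the largest Hausdorff dimension of a proper closed subset of $\M$ invariant under the horocycle flow.
\item In all cases, $\beta - 1 \leq \dimH E(\M) \leq \beta - 1/2$.
\end{enumerate}
The upper bounds apply to every proper horocycle flow orbit closure.
\end{theorem}

The case without rel is deduced from the next two results. Denote the horocycle flow by $u_s$ and the geodesic flow by $g_t$. A \emph{limit measure} of $x$ is a weak-$*$ accumulation point of $\frac1T\int_0^T \delta_{u_sx}\,ds$ as $T \to \infty$. Call a horocycle invariant probability measure $\nu$ \emph{tame} if the family $\{g_{-t}\nu\}_{t \geq 0}$ is tight in $\M \setminus \N$ for every invariant subvariety $\N \subsetneq \M$, the empty one included. Let $E_0(\M) \subseteq E(\M)$ be the set of points with a limit measure that is not tame.

\begin{theorem}
\label{theo:wild}
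For every $\M$ we have $\dimH E_0(\M) = \beta - 1$.
\end{theorem}

\begin{theorem}
\label{theo:tame}
If $\M$ has no rel, then $\mu$ is the only tame measure on $\M$.
\end{theorem}

Theorem \ref{theo:tame} is a form of a conjecture of Forni \cite{Fo21}. Solan \cite{S26} has announced a classification of horocycle invariant measures that implies it for every $\M$, with a sketch of proof based on Ratner's drift argument and on simplicity of the Lyapunov spectrum. Our proof is different and uses neither. We do not prove the equality $\dimH E(\M) = \beta-1$ for subvarieties that have both rel and higher rank. For those, Theorem \ref{theo:wild} reduces it to Solan's announced result; see the end of \S 6.

The bound $\beta - 1/2$ and the rank one case come from a large deviation estimate, combined with the covering argument of \cite{AH21}, which goes back to Bourgain and Katz. Katz \cite{K21} also obtained bounds independent of the spectral gap for hyperbolic surfaces. Theorem \ref{theo:wild} rests on a version for strata of the linearization technique of Dani and Margulis \cite{DM93}. For certain rank one subvarieties, such techniques and much finer information on generic points are due to Bainbridge, Smillie, and Weiss \cite{BSW22} and Chaika, Weiss, and Ygouf \cite{CWY23}. The proof of Theorem \ref{theo:tame} follows the scheme of \cite{BFLM11} and \cite{LMW22}: obtain a positive dimension, improve it, and conclude with the spectral gap. The last step was carried out for strata by Sanchez \cite{Sa23}. We obtain the first step from Jensen's inequality instead of a closing lemma, and the second from a Gaussian computation instead of a projection theorem.

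\subsection*{Open questions.} The closed invariant sets of dimension $\beta-1$ that we exhibit are not orbit closures. This leaves the following question.

\begin{question}
Does every proper horocycle flow orbit closure have Hausdorff dimension at most $\beta - 2$?
\end{question}

\subsection*{Outline of the paper.} In \S 2 we collect background. In \S 3 we prove the large deviation estimate and in \S 4 the linearization theorem. In \S 5 we prove Theorem \ref{theo:wild}. In \S 6 we prove Theorems \ref{theo:tame} and \ref{theo:main}.

\section{The Teichm\"uller horocycle flow}

\subsection*{Outline of this section.} We fix notation, state the recurrence results we need, and prove the lower bounds. Passing to holonomy double covers, we assume that $\M$ consists of Abelian differentials. We write $G = \mathrm{SL}(2,\R)$ and
\[
g_t = \begin{pmatrix} e^t & 0 \\ 0 & e^{-t} \end{pmatrix}, \qquad
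u_s = \begin{pmatrix} 1 & s \\ 0 & 1 \end{pmatrix}, \qquad
\bar u_s = \begin{pmatrix} 1 & 0 \\ s & 1 \end{pmatrix}.
\]
The constants in $\lesssim$, $\asymp$, and $O(\cdot)$ may depend on data fixed beforehand.

\subsection*{The AGY metric.} Consider marked translation surfaces of any area in the stratum of $\M$, with underlying surface $S$ and singular set $\Sigma$. We denote a surface and its period class in $H^1(S,\Sigma;\C)$ by the same letter, $q = q_1+iq_2$. If the straight segment from $q$ to $q+v$ lifts to a path of marked surfaces, we denote its endpoint by $q+v$. Then $g(q+v) = gq+gv$. We write $\sys(q)$ for the length of the shortest saddle connection after rescaling to unit area, and say that $q$ lies \emph{over} $K \subseteq \M$ if its rescaling projects into $K$. The norm of Avila, Gou\"ezel, and Yoccoz \cite{AGY06} is
\[
\|v\|_q := \sup_\gamma |v(\gamma)|/|q(\gamma)|,
\]
where $\gamma$ runs over saddle connections. We measure distances with it. For $g \in G$,
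\begin{equation}
\label{eq:lip}
\|v\|_{gq} \leq \|g\| \, \|v\|_q, \qquad \|gv\|_{gq} \leq \|g\|^2 \|v\|_q.
\end{equation}

\begin{lemma}
\label{lem:chart}
There is $c_0>0$ such that, for every $q$ and $\|v\|_q \leq 10c_0$, the surface $q+v$ exists and is $(1+O(\|v\|_q))$-bi-Lipschitz to $q$ by a map respecting the markings. The norms $\|\cdot\|_q$ and $\|\cdot\|_{q+v}$ agree up to a factor of $2$.
\end{lemma}

\begin{proof}
The class $v$ defines an equivariant function on the lifts of $\Sigma$ to the universal cover of $S$. Flat geodesics between these points are concatenations of saddle connections, so $\|v\|_q$ is the Lipschitz constant of this function. McShane's formula gives an equivariant $2\|v\|_q$-Lipschitz extension $h$. Adding $\theta h$ to the developing map, $0 \leq \theta \leq 1$, gives a bi-Lipschitz path of translation structures with the same cone angles and with periods $q+\theta v$. The description of the norm as a Lipschitz constant gives the last claim.
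\end{proof}

\subsection*{Sheets.} By \cite{EM18, EMM15}, every ergodic probability measure for the upper triangular group is the affine measure of an invariant subvariety, there are countably many such subvarieties, and every closed $G$-invariant set is a finite union of them. The marked surfaces over a subvariety form a locally finite union of \emph{sheets}. A sheet $\cL$ is a connected component of the set of surfaces with periods in $L_\C = L \oplus iL$, for a subspace $L \subseteq H^1(S,\Sigma;\R)$. It is $\mathrm{GL}^+(2,\R)$-invariant. The affine measure gives $L$ a volume form, and mapping classes respect these forms. Let $p$ be the projection to absolute cohomology. Then $p(L)$ is symplectic \cite{AEM17} and invariant under the Hodge star \cite{F16a}. The cone over a subvariety is algebraic \cite{F16b}.

Fix a sheet $\hM$ of $\M$, with subspace $V$ and stabilizer $\Gamma$ in the mapping class group. Put $d = \dim V$, so that $\beta = 2d-1$. We lift measures to the unit area locus $\hM_1$ without changing notation. Given $\N \subsetneq \M$, the part of $\hM$ over $\N$ is a locally finite union of sheets of subvarieties of $\N$. We call them \emph{$\N$-sheets}. They form finitely many $\Gamma$-orbits, because a fixed compact set meets every $G$-orbit. The \emph{codimension} of $\cL$ is $d - \dim L$. For $\eta \leq c_0$, we say that $q$ is \emph{$\eta$-close} to $\cL$ if $q+v \in \cL$ for some $\|v\|_q \leq \eta$.

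\subsection*{Recurrence.} We use the following two results.

\begin{theorem}[{\cite[Theorem 6.3]{MW02}}]
\label{theo:mw}
There are $C,a>0$ with the following property. If every saddle connection has length at least $1$ on $u_sx$ for some $s \in [0,T]$, then $|\{s \in [0,T] : \sys(u_sx) < r\}| \leq Cr^aT$ for all $r>0$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 2.13 and its proof]{EMM15}}]
\label{theo:emm}
Let $\N \subsetneq \M$ be an invariant subvariety, possibly empty. There are $f_\N \colon \M \to [1,\infty]$ and $b,c>0$ such that:
\begin{enumerate}
\item $f_\N$ is bounded on a set if and only if the set is relatively compact in $\M \setminus \N$;
\item $\int_0^1 f_\N(g_tu_sx)\,ds \leq be^{-ct}f_\N(x)+b$ for all $x$ and $t \geq 0$;
\item for each compact $K \subseteq \M$ there is $D$ such that $f_\N(x) \leq D\eta^{-D}$ whenever $x \in \hM_1$ lies over $K$ and is not $\eta$-close to an $\N$-sheet.
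\end{enumerate}
\end{theorem}

The cited proposition states that $\log f_\N$ varies boundedly under bounded elements of $G$, and that circle averages contract $f_\N$ by an arbitrarily small factor up to an additive constant. Comparing circles with horocycle arcs and iterating gives (2). Property (3) is read off from the definition of $f_\N$. On a compact set, up to bounded terms and factors, it is a sum of boundedly many negative powers of distances to sheets.

\subsection*{Hausdorff dimension.} The next lemma is the covering argument of \cite{K21, AH21}.

\begin{lemma}
\label{lem:cover}
Let $X_m$ be subsets of a compact subset of $\hM_1$, and let $r_m \to 0$ geometrically. If the $r_m$-neighborhood of $X_m$ has measure $O(r_m^\sigma)$, then $\dimH \limsup X_m \leq \beta-\sigma$.
\end{lemma}

\begin{proof}
A maximal $r_m$-separated subset of $X_m$ gives a cover by $O(r_m^{\sigma-\beta})$ balls of radius $r_m$, and $\sum_m r_m^{\sigma-\beta+s}$ converges for $s>\beta-\sigma$.
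\end{proof}

\begin{proposition}
\label{prop:lower}
The set $Z \subseteq \M$ of surfaces with a horizontal saddle connection of length at most $1$ is closed, horocycle invariant, contained in $E_0(\M)$, and of Hausdorff dimension $\beta-1$.
\end{proposition}

\begin{proof}
The first two claims are clear. The sets $g_{-t}Z$ leave every compact set, so $Z$ carries no tame measure. The map $x \mapsto x_2$ is a submersion from $\hM_1$ to $V$. Hence each equation $x_2(\gamma)=0$, with $\gamma$ nonzero on $V$, defines a hypersurface. The set $Z$ lies in countably many of these and contains an open piece of one.
\end{proof}

\section{Large deviations}

\subsection*{Outline of this section.} Write $A_Tf(x) = \frac1T\int_0^T f(u_sx)\,ds$. Small eigenvalues slow down the decay of the variance of $A_Tf$. We show that they do not affect its large deviations, and deduce two of the upper bounds in Theorem \ref{theo:main}.

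\begin{theorem}
\label{theo:ld}
For all $f \in C_c(\M)$ and $\epsilon,\delta \in (0,1)$,
\[
\mu\{|A_Tf - \mu(f)| > \epsilon\} \lesssim T^{-1+\delta}.
\]
\end{theorem}

\begin{proof}
Let $\phi$ be a bounded $\mathrm{SO}(2)$-invariant function and let $S_t\phi(y)$ be the average of $\phi(g_tky)$ over $k \in \mathrm{SO}(2)$. We first show that, for every $\epsilon>0$,
\begin{equation}
\label{eq:circle}
\mu\{|S_t\phi - \mu(\phi)|>\epsilon\} \lesssim e^{-2(1-\delta)t}.
\end{equation}
Assume $\mu(\phi)=0$. Where the foliated Laplacian has spectral value $(1-\lambda^2)/4$, the operator $S_t$ acts by the spherical function $\Xi_\lambda(t)$. For $t>0$ this is strictly increasing in $\lambda \in [0,1]$. It satisfies $|\Xi_\lambda| \leq \Xi_{\Re \lambda}$, and $\Xi_\lambda(t) \asymp e^{-(1-\lambda)t}$ for fixed $\lambda \in (0,1]$. Avila and Gou\"ezel \cite{AG13} proved that the spectrum in any compact subset of $[0,1/4)$ consists of finitely many eigenvalues. Thus $\phi = \phi_1+\dots+\phi_J+\phi'$, where the $\phi_j$ are eigenfunctions with distinct parameters $\lambda_j \in (\delta,1)$ and $\|S_t\phi'\|_2 \lesssim e^{-(1-\delta)t}$.

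Choose polynomials $P_j$ with $P_j(\Xi_{\lambda_i}(1)) = \delta_{ij}$. Then
\[
\Xi_{\lambda_j}(t)\phi_j = S_tP_j(S_1)\phi - P_j(S_1)S_t\phi'.
\]
The first term on the right is bounded pointwise by a constant $B$ independent of $t$. Chebyshev's inequality for the second gives
\[
\mu\{\Xi_{\lambda_j}(t)|\phi_j| > B+1\} \lesssim e^{-2(1-\delta)t}.
\]
Using this at time $t-t_0$, for a large constant $t_0$, we can replace $B+1$ by $\epsilon/(J+1)$. Together with Chebyshev's inequality for $S_t\phi'$ this proves (\ref{eq:circle}).

Now put
\[
F_t(y) := \int_0^1 f(g_tu_sy)\,ds - \mu(f) = A_{e^{2t}}f(g_ty)-\mu(f).
\]
For $h \in G$ near $1$ we have $u_sh = bu_{s'}$, with $b$ lower triangular and near $1$, and with $s \mapsto s'$ near the identity in the $C^1$ topology. Hence
\begin{equation}
\label{eq:equi}
\sup_{t \geq 0}\, \sup_y |F_t(hy)-F_t(y)| \to 0 \quad \text{as } h \to 1.
\end{equation}
Write $u_s = b_sk_s$, with $b_s$ lower triangular and $k_s \in \mathrm{SO}(2)$. The elements $g_tb_sg_{-t}$, for $t \geq 0$ and $s \in [0,1]$, lie in a compact set $Y$. Let $\phi(y)$ be the supremum of $|F_\tau(hky)|$ over $h \in Y$ and $k \in \mathrm{SO}(2)$. Ergodicity of the horocycle flow and (\ref{eq:equi}) give $\mu(\phi) \to 0$ as $\tau \to \infty$. For fixed $\tau$ and $t \to \infty$,
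\[
|F_t(y)| \leq \int_0^1 |F_\tau(g_{t-\tau}u_sy)|\,ds + o(1) \leq C\,S_{t-\tau}\phi(y)+o(1)
\]
uniformly in $y$, with $C$ absolute. Choose $\tau$ with $C\mu(\phi)<\epsilon/2$ and apply (\ref{eq:circle}).
\end{proof}

\begin{proposition}
\label{prop:half}
We have $\dimH E(\M) \leq \beta-1/2$. If $\M$ has rank one, then $\dimH E(\M) \leq \beta-1$.
\end{proposition}

\begin{proof}
It suffices to fix a Lipschitz function $f \in C_c(\M)$ and $\epsilon>0$, and to treat the points $x$ of a compact set with $\limsup |A_Tf(x)-\mu(f)|>4\epsilon$. For a geometric sequence $T_m$ with ratio close to $1$, these points lie in infinitely many of the sets $\{|A_{T_m}f-\mu(f)|>3\epsilon\}$. By (\ref{eq:lip}), $A_Tf$ varies by at most $\epsilon$ on balls of radius $cT^{-2}$. Theorem \ref{theo:ld} and Lemma \ref{lem:cover} give the bound $\beta-1/2$.

In rank one we can use balls of radius $cT^{-1}$, which gives $\beta-1$. Indeed, a point of such a ball has the form $h(x+v)$, where $h \in G$ and $v \in \ker p$ satisfy $\|h-1\|+\|v\|_x \lesssim c/T$. For $T = e^{2t}$ we have $\|g_{-t}hg_t - 1\| \lesssim c$, so (\ref{eq:equi}) controls the effect of $h$. The class $v$ is the coboundary of a function on $\Sigma$, so $|u_sv(\gamma)| \lesssim c$ for every path $\gamma$ and every $s \in [0,T]$. Thus $u_sx$ and $u_s(x+v)$ are $O(c)$-close whenever one of them lies in the support of $f$.
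\end{proof}

\section{Linearization}

\subsection*{Outline of this section.} We show that the time a horocycle arc spends very close to an invariant subvariety is mostly due to very few sheets. Fix $\N \subsetneq \M$. In this section, sheet means $\N$-sheet.

\begin{theorem}
\label{theo:lin}
For every compact $K \subseteq \M$ there are $C,a>0$ with the following property. For all $x \in \hM_1$ and $T \geq 3$ there is a set $\mathcal{S}$ of at most $C(\log T)^C$ sheets such that, for all $\eta \leq c_0$, the set
\[
\{s \in [0,T] : u_sx \text{ lies over } K \text{ and is $\eta$-close to a sheet not in } \mathcal{S}\}
\]
has measure at most $C(\log T)^C\eta^aT$.
\end{theorem}

\subsection*{Counting sheets in the cusp.} An AGY ball can meet many sheets, because it allows many Dehn twists in cylinders of large modulus. We refine the norm to prevent this. Given a cylinder with core curve $\gamma$ and a saddle connection $\sigma$ crossing it, put $\zeta(q) = q(\sigma)/q(\gamma)$, oriented so that $\Im\zeta$ is the modulus. The differential
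\[
d\zeta(v) = \frac{v(\sigma)q(\gamma)-v(\gamma)q(\sigma)}{q(\gamma)^2}
\]
does not change when $\sigma$ is twisted about $\gamma$, so $|d\zeta(v)| \leq (1+2\Im\zeta)\|v\|_q$. Define
\[
\|v\|_q^* := \max\{\|v\|_q, \, \sup |d\zeta(v)|\},
\]
the supremum running over all cylinders and crossing saddle connections. Up to a bounded factor, only cylinders of modulus at least $2$ matter, with one choice of $\sigma$ for each. These cylinders are disjoint, so their number is bounded.

The next result is where algebraicity enters. It was put to a similar use by Dozier \cite{D23}.

\begin{proposition}
\label{prop:mult}
There are $c_1,C>0$ such that, for every $q$, the ball $\{q+v : \|v\|_q^* \leq c_1\}$ meets at most $C\Lambda^C$ sheets, where $\Lambda = 2+|\log\sys(q)|$.
\end{proposition}

\begin{proof}
Cover the Deligne--Mumford compactification of the moduli space of $(S,\Sigma)$ by finitely many plumbing polydiscs, each relatively compact in a larger one. Let $B$ be the ball of radius $2c_1$. By Lemma \ref{lem:chart}, its surfaces are $(1+O(c_1))$-quasiconformal to each other. So for small $c_1$ the ball lies over a single polydisc. Write the plumbing parameters as $e^{2\pi i\theta_j}$, with $\theta_j$ holomorphic on $B$. Let $m_j$ be the modulus of the maximal flat cylinder homotopic to the $j$-th plumbing annulus, or $0$ if there is none. We claim that on $B$
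\begin{equation}
\label{eq:modulus}
\Im\theta_j = m_j+O(\Lambda).
\end{equation}

The plumbing annulus is $\{0<\Im w<M\}/\mathbf{Z}$, with $M = \Im\theta_j+O(1)$. For a fixed small threshold, it contains the hyperbolic thin part around its core curve. By the Schwarz lemma, any homotopic annulus lies in that thin part after removing two collars of bounded modulus. Hence $m_j \leq M+O(1)$.

Conversely, write the unit area form as $\varphi(w)\,dw$. The function $\varphi$ has no zeros. At distance at least $1$ from the boundary it is bounded, by the mean value inequality. Its maximum modulus on each horizontal circle is at least the systole. Harnack's inequality therefore gives $\log|\varphi| = O(\Lambda)$ at distance at least $2$ from the boundary. Write $\varphi = e^{2\pi ikw+h(w)}$ with $h$ periodic. If $k \neq 0$, averaging $\log|\varphi|$ over circles gives $M = O(\Lambda)$. If $k=0$, the Fourier expansion shows that $h$ is constant up to an error $O(\Lambda e^{-2\pi y})$ at distance $y \geq 3$ from the boundary. Then the flat coordinate is nearly affine in $w$ for $y \geq C\Lambda$, and there is a flat cylinder of modulus $M-O(\Lambda)$. This proves (\ref{eq:modulus}).

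Suppose $m_j$ exceeds a large constant somewhere on $B$. The maps of Lemma \ref{lem:chart} carry the cylinder to annuli with no singularities inside, whose boundary curves pass through singularities and have length comparable to the circumference. So the cylinder persists on $B$, with modulus $\Im\zeta+O(1)$. On the other hand,
\[
\zeta(q+v)-\zeta(q) = \frac{d\zeta(v)}{1+v(\gamma)/q(\gamma)} = O(1).
\]
Thus $m_j$ always has bounded oscillation on $B$. By (\ref{eq:modulus}) and the Borel--Carath\'eodory inequality, $\theta_j$ has oscillation $O(\Lambda)$ on the ball of radius $c_1$.

This ball therefore lies over $O(\Lambda^C)$ regions of Teichm\"uller space of the form $\{|\Re\theta_j - n_j/4|<1/4 \text{ for all } j\}$, with $n_j \in \mathbf{Z}$. Each region maps injectively onto one of finitely many sectors of the polydisc. The $\N$-sheets belong to finitely many algebraic varieties. Over a sector, the smooth locus of each of them is a relatively compact semianalytic subset of the projectivized Hodge bundle, so it has finitely many components. Each component determines one sheet, and every sheet meeting the region arises this way.
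\end{proof}

\subsection*{Proof of the linearization theorem.} The idea is to follow a sheet from the horocycle up into the Teichm\"uller disk, and to stop when it ceases to be close.

\begin{proof}[Proof of Theorem \ref{theo:lin}]
We may assume that $T$ is a power of $2$, that $\eta$ is small, and that some $u_sx$ with $s \in [0,T]$ lies over $K$. For $\tau = s+iy$ let $x^\tau = \left(\begin{smallmatrix} 1 & s \\ 0 & y\end{smallmatrix}\right)x$. Its period class is $x_1+\tau x_2$, and $x^{s+i} = u_sx$. For a dyadic interval $I \subseteq [0,T]$ with $|I| \geq 1$, put
\[
Q_I = I+i(0,|I|], \qquad Q_I^+ = I+i[|I|/4,|I|],
\]
and let $\tau_I$ be the top left corner of $Q_I$. For real $a,b$ and $\tau \in Q_I$,
\begin{equation}
\label{eq:mono}
|a+\tau b| \leq 3|a+\tau_Ib|.
\end{equation}

Choose a Hermitian norm $|\cdot|_I$ uniformly comparable to $\|\cdot\|_{x^{\tau_I}}$ and define
\[
|v|_{I,\tau}^2 := |v|_I^2+\sum \left|\frac{v(\sigma)x^\tau(\gamma)-v(\gamma)x^\tau(\sigma)}{x^{\tau_I}(\gamma)^2}\right|^2,
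\]
summing over the cylinders of modulus at least $2$ on $x^{\tau_I}$. By (\ref{eq:mono}) we have $|v|_{I,\tau} \lesssim \|v\|^*_{x^\tau}$ on $Q_I$. The two norms are comparable on $Q_I^+$, which has bounded hyperbolic diameter.

The norm $|\cdot|_{I,\tau}$ is the pullback of a fixed Hermitian norm by a linear injection $\iota_\tau$ that is affine in $\tau$. Given a subspace $L$ with basis $e_1,\dots,e_k$, put
\[
P_0(\tau) = \iota_\tau e_1 \wedge \dots \wedge \iota_\tau e_k, \quad P_1(\tau) = \iota_\tau x^\tau \wedge P_0(\tau), \quad \Phi_I(L) = \frac{\sup_{Q_I}|P_1|}{\sup_{Q_I}|P_0|}.
\]
Let $\rho_L(\tau)$ be the distance from $x^\tau$ to $L_\C$ in the norm $\|\cdot\|^*_{x^\tau}$. Then
\begin{equation}
\label{eq:ratio}
|P_1|/|P_0| \lesssim \rho_L \ \text{ on } Q_I, \qquad |P_1|/|P_0| \asymp \rho_L \ \text{ on } Q_I^+.
\end{equation}
The $P_j$ are polynomials of bounded degree. By the Remez inequality, on each horizontal segment of $Q_I$ the proportion of points with $|P_j|<\epsilon\sup_{Q_I}|P_j|$ is $O(\epsilon^a)$, for some fixed $a>0$. Hence $\rho_L \asymp \Phi_I(L)$ on $99\%$ of $Q_I^+$.

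This has two consequences. First, if $I'$ is the parent of $I$, then $Q_I^+$ and $Q_{I'}^+$ share a sixth of the larger box, so $\Phi_I(L) \asymp \Phi_{I'}(L)$. Second, the AGY distance from $x^\tau$ to $L_\C$ is $O(\Phi_I(L))$ on all of $Q_I^+$, because $x^\tau$ is affine in $\tau$ and the AGY norms on $Q_I^+$ are comparable.

Fix a small $c_2>0$ and suppose $\Phi_I(L) \leq c_2$. For $\tau \in Q_I^+$, the surfaces $x^\tau+v$ with $\|v\|_{x^\tau}<c_0$ and periods in $L_\C$ form a nonempty convex set. By continuity all these sets lie in one component $\cL$ of the set of surfaces with periods in $L_\C$. We then say that $I$ \emph{follows} $\cL$. If also $\Phi_{I'}(L) \leq c_2$, then $I'$ follows the same $\cL$. If $I$ follows $\cL$ and $c_2$ is small enough, then $\cL$ meets the ball of Proposition \ref{prop:mult} around $x^\tau$ for $99\%$ of $\tau \in Q_I^+$. Since $|\log\sys(x^\tau)| \lesssim \log T$, Fubini's theorem shows that each $I$ follows $O((\log T)^C)$ sheets. Let $\mathcal{S}$ be the set of sheets followed by $[0,T]$.

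Suppose $u_sx$ lies over $K$ and is $\eta$-close to $\cL \notin \mathcal{S}$. Let $I_0 \ni s$ have length one. Moduli of cylinders are bounded on $Q_{I_0}^+$, so $\rho_L \lesssim \eta$ there, and $I_0$ follows $\cL$. Passing to parents we reach an interval $I \ni s$ that follows $\cL$ while $\Phi_{I'}(L)>c_2$. Then $\Phi_I(L) \gtrsim 1$, and (\ref{eq:ratio}) for $I$ gives
\[
|P_1(s+i)| \lesssim \eta\sup_{Q_I}|P_0| \lesssim \eta\sup_{Q_I}|P_1|.
\]
For a given pair $(I,\cL)$ this confines $s$ to a set of measure $O(\eta^a|I|)$. Summing over all dyadic intervals and the sheets they follow finishes the proof.
\end{proof}

\section{Limit measures that are not tame}

\subsection*{Outline of this section.} We prove Theorem \ref{theo:wild}. By Theorem \ref{theo:lin}, an arc that concentrates near $\N$ spends a long time near one sheet. We treat sheets of codimension at least two by a volume estimate, and sheets of codimension one by a Diophantine condition.

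\subsection*{Returns to the same sheet.} The following estimate uses only the volume forms on the sheets.

\begin{proposition}
\label{prop:return}
Let $K \subseteq \M$ be compact. There is $\eta_0>0$ such that, for $R \geq 1$, the following set has measure $O(R^{-w})$: the image in $\M$ of the set of $q \in \hM_1$ such that $q$ and $u_Rq$ lie over $K$ and are $\eta_0$-close to the same $\N$-sheet of codimension $w$.
\end{proposition}

\begin{proof}
We may assume that $K$ is rotation invariant. Since $u_R = kg_tk'$ with $k,k' \in \mathrm{SO}(2)$ and $e^t \geq R$, we may replace $u_R$ by $g_t$. We estimate flat volume among surfaces of area in $[1,2]$, and replace $\Gamma$ by a finite index subgroup acting freely. Consider boxes
\[
B(r) = z+D(r)+iD(r), \qquad D(r) = \{v \in V : \|v\|_z \leq r\},
\]
centered at a point $z$ of a sheet $\cL$, with $r$ so small that the $\Gamma$-translates of $B(100r)$ are disjoint. By compactness it suffices to fix two such boxes $B_1,B_2$, with sheets $\cL_1,\cL_2$ of codimension $w$. We must bound the volume of the set of $q \in B_1(r)$ such that $g_tq \in \phi B_2(r)$ for some $\phi \in \Gamma$ with $\phi\cL_2 = \cL_1$.

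Fix the imaginary part $q_2$. For each $\phi$ that occurs, let $P_\phi$ be the slice of $\phi B_2(r)$ with imaginary part $e^{-t}q_2$. By (\ref{eq:lip}), $\|e^{-t}v\|_q \leq \|v\|_{g_tq}$. So the sets $g_{-t}P_\phi$ lie in the slice of $B_1(10r)$ with imaginary part $q_2$, and they are pairwise disjoint. Each is a translate of $e^{-t}\phi D_2(r)$ centered on $L_1$. As $\phi$ respects the volume forms, each has volume $\asymp e^{-dt}$ in $V$ and meets $L_1$ in a set of volume $\asymp e^{-(d-w)t}$. Hence there are $O(e^{(d-w)t})$ of them, of total volume $O(e^{-wt})$. Integrate over $q_2$.
\end{proof}

\subsection*{Diophantine points.} Fix $\N$ and a Euclidean norm on $H^1(S,\Sigma;\R)$. Let $L_1,\dots,L_k$ be the subspaces of representatives of the $\Gamma$-orbits of $\N$-sheets of codimension one. Say that a hyperplane of $V$ has \emph{height at most $H$} if it is the kernel of an integral homology class of norm at most $H$, or if it equals $\phi L_j$ for some $\phi \in \Gamma$ acting with norm at most $H$. Mapping classes act by integer matrices, so there are $O(H^C)$ such hyperplanes. Call $x \in \hM_1$ \emph{$A$-Diophantine} if
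\[
\mathrm{dist}(x_2,L) \geq 2H^{-A}
\]
for all $H \geq 2$ and all $L$ of height at most $H$.

If $x$ is not $A$-Diophantine for any $A$, then either $x_2$ lies on one of these hyperplanes, or for each $A$ the inequality fails for arbitrarily large $H$. In the second case Lemma \ref{lem:cover} applies with $\sigma = 1-C/A$. So these points form a set of dimension at most $\beta-1$.

Now fix $A \in \mathbf{N}$, $\epsilon \in (0,1/5)$, and a compact set $X \subseteq \hM_1$. Let $K = \{\sys \geq r\}$, where $Cr^a \leq \epsilon$ in Theorem \ref{theo:mw}. Suppose $x \in X$ is $A$-Diophantine, $T$ is large, and $x'$ is within $T^{-2}$ of $x$. Then
\begin{equation}
\label{eq:dio}
\mathrm{dist}(x_2',L) \geq H^{-A} \quad \text{for $L$ of height at most $H$, if } 2 \leq H \leq T^{1/A}.
\end{equation}

\begin{lemma}
\label{lem:nondiv}
In this situation, let $R$ be large, $R^{2A} \leq T$, and $T' \geq R^{2A+2}$. Then $g_{-\log R}u_sx'$ lies over $K$ for all $s \in [0,T']$ outside a set of measure $\epsilon T'$.
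\end{lemma}

\begin{proof}
A saddle connection with holonomy $(a,b)$ on $x'$ has holonomy $((a+sb)/R,Rb)$ on $g_{-\log R}u_sx'$. If it is shorter than $1$ at $s=0$, then $|a|,|b|<R$, so its homology class has norm at most $R^2$. Its norm as a functional on $V$ is bounded below, as $X$ is compact. By (\ref{eq:dio}), $|b| \gtrsim R^{-2A}$, so it is longer than $1$ at $s=T'$. Apply Theorem \ref{theo:mw}.
\end{proof}

\subsection*{Concentration near a subvariety.} Let $0<\kappa \leq \delta \leq 1/(100A^2)$ and put $a_T = g_{-(\delta/2)\log T}$. Let $X_T$ be the set of $A$-Diophantine points $x \in X$ such that, for a set of $s \in [0,T]$ of measure at least $\epsilon T$, the surface $a_Tu_sx$ lies over $K$ and is $T^{-\kappa}$-close to an $\N$-sheet.

\begin{proposition}
\label{prop:conc}
The $T^{-2-2\delta}$-neighborhood of $X_T$ has measure $O(T^{-2+8\delta})$.
\end{proposition}

\begin{proof}
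Let $T$ be large and let $x'$ be within $T^{-2-2\delta}$ of $x \in X_T$. By (\ref{eq:lip}), $a_Tu_sx'$ is $O(T^{-\delta})$-close to $a_Tu_sx$ for $s \in [0,T]$. These points form a horocycle arc of length $T^{1-\delta}$ starting at $y = a_Tx'$. Apply Theorem \ref{theo:lin} to it, with a compact neighborhood $K'$ of $K$. We obtain a single sheet $\cL$ and a set $J \subseteq [0,T^{1-\delta}]$ with $|J| \geq T^{1-2\delta}$, such that $u_sy$ lies over $K'$ and is $O(T^{-\kappa})$-close to $\cL$ for all $s \in J$.

We claim that $\cL$ has codimension at least two. Suppose $L$ is a hyperplane of $V$. Since $p(L)$ and $p(V)$ have even dimension, they coincide. The space $\ker p \cong \R^\Sigma/\R$ has a Euclidean norm invariant under mapping classes. Let $\rho$ be a unit vector of $V \cap \ker p$ orthogonal to $L \cap \ker p$. Let $\ell$ be the functional on $V$ with kernel $L$ and $\ell(\rho)=1$. The values of $\rho$ on paths are bounded, so $\|\rho\|_q \lesssim 1/\sys(q)$ for every $q \in \hM_1$. The construction is equivariant up to sign, and sheets are locally finite. Hence, for $q = u_sy$ with $s \in J$, we have $|\ell(q)| \lesssim T^{-\kappa}$ and
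\[
q-\ell(q)\rho \in \cL.
\]
Applying $G$, this last relation holds for every $q \in Gx'$.

Taking real parts gives $|\ell(x_1')+s\ell(x_2')| \leq T^{\delta/2}$ for two values $s \in [0,T]$ at distance $\gtrsim T^{1-2\delta}$. Therefore
\begin{equation}
\label{eq:small}
|\ell(x_1')| \leq T^{3\delta}, \qquad |\ell(x_2')| \leq T^{-1+3\delta}.
\end{equation}
Put $R = T^{4\delta}$. By Lemma \ref{lem:nondiv} there is $s \leq R^{2A+2}$ such that $q = g_{-\log R}u_sx'$ lies over $K$. By (\ref{eq:small}), $|\ell(q)| \lesssim T^{-\delta}$, so $q$ is $c_0$-close to $\cL$. Choose $\phi \in \Gamma$ with $\phi^{-1}q$ in a fixed compact subset of $\hM_1$. Then $\phi^{-1}\cL$ belongs to a fixed finite set, and by (\ref{eq:lip}) the norm of $\phi$ is $O(R^{2A+3})$. So $L$ has height at most $R^{2A+4}$, and (\ref{eq:dio}) gives $\mathrm{dist}(x_2',L) \geq T^{-1/2}$. As $x_2'-\ell(x_2')\rho \in L$, this contradicts (\ref{eq:small}). The claim follows.

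The pairs $(s,R) \in [0,T]^2$ with $s,s+R \in J$ and $R \geq |J|/2$ have measure $\gtrsim T^{2-4\delta}$. For each of them $u_sy$ lies in a set of Proposition \ref{prop:return} with $w \geq 2$, and these sets have measure $O(T^{-2+4\delta})$. By Fubini's theorem and the invariance of $\mu$, the possible points $y$, and hence the points $x'$, have measure $O(T^{-2+8\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:wild}]
The lower bound is Proposition \ref{prop:lower}. Let $b,c,D$ be as in Theorem \ref{theo:emm} for $\N$ and $K$. Let $F$ be the closure of $\{f_\N \leq 2b/\epsilon\}$, a compact subset of $\M \setminus \N$. Let $X'$ be the set of $A$-Diophantine $x \in X$ that have a limit measure $\nu$ with $(g_{-t}\nu)(F)<1-5\epsilon$ for some $t \geq 0$. Up to a set of dimension at most $\beta-1$, the set $E_0(\M)$ is covered by countably many sets $X'$. So it suffices to show $\dimH X' \leq \beta-1$.

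Given $\delta$, take $\kappa = \min\{\delta,c\delta/(4D)\}$. Suppose $x \in X$ is $A$-Diophantine and $x \notin X_T$ for all large powers $T$ of $2$. By Lemma \ref{lem:nondiv} and Theorem \ref{theo:emm}(3), we have $f_\N(a_Tu_sx) \leq DT^{c\delta/4}$ for all $s \in [0,T]$ outside a set of measure $2\epsilon T$. Fix $t \geq 0$. For such $s$ and large $T$, Theorem \ref{theo:emm}(2) gives
\[
T^{-\delta}\int_s^{s+T^\delta} f_\N(g_{-t}u_{s'}x)\,ds' \leq be^{ct}T^{-c\delta/2}f_\N(a_Tu_sx)+b \leq 2b.
\]
Average over $s \in [0,T']$, for any $T' \in [T/2,T]$, and use Markov's inequality. This shows that every limit measure of $x$ has $(g_{-t}\nu)(F) \geq (1-4\epsilon)(1-\epsilon)$, so $x \notin X'$. Thus $X' \subseteq \limsup X_{2^m}$. Proposition \ref{prop:conc} and Lemma \ref{lem:cover} give
\[
\dimH X' \leq \beta-\frac{2-8\delta}{2+2\delta}.
\]
The set $X'$ does not depend on $\delta$, so we may let $\delta \to 0$.
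\end{proof}

\section{Tame measures}

\subsection*{Outline of this section.} We prove Theorem \ref{theo:tame} by showing that tame measures have positive, and then full, dimension transversally to the $G$-orbits. Assume that $\M$ has no rel. If $d=2$, then $\M$ is a closed orbit and the theorem follows from the classification of horocycle invariant measures \cite{R92}. So we assume $d \geq 4$.

\subsection*{The set of tame measures.} Let $\cC$ be the set of tame measures. It is convex and $g_t$-invariant. Write $\nu \in \cC$ as an average of arcs $g_tu_{[0,1]}y$, with $y$ distributed according to $g_{-t}\nu$, and let $t \to \infty$. Theorem \ref{theo:emm} gives $\nu(f_\N) \leq b$. Hence $\cC$ is uniformly tight in each $\M \setminus \N$, and compact. Tame measures do not charge surfaces with horizontal saddle connections, so Theorem \ref{theo:mw} gives
\begin{equation}
\label{eq:tail}
\nu\{\sys<r\} \leq Cr^a \qquad (\nu \in \cC).
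\end{equation}
By the results of \cite{EM18, EMM15} recalled in \S 2, the only $g_t$-invariant element of $\cC$ is $\mu$. Thus $\frac1\tau\int_0^\tau g_t\nu\,dt \to \mu$ uniformly on $\cC$. Since $\mu$ is ergodic, it follows that, for bounded continuous $\psi$,
\begin{equation}
\label{eq:birk}
\sup_{\nu \in \cC}\int\Big|\frac1\tau\int_0^\tau\psi(g_tz)\,dt-\mu(\psi)\Big|\,d\nu(z) \to 0 \quad \text{as } \tau \to \infty.
\end{equation}

\subsection*{Tubes.} Identify $V$ with $p(V)$. For $y \in \hM_1$ let $W_y$ be the symplectic complement of $\langle y_1,y_2\rangle$ in $V$. Let $N_y = W_y \oplus iW_y = \R^2 \otimes W_y$, of dimension $n = \beta-3$, and let $|\cdot|_y$ be the Hodge norm. The space $W_y$ is constant along $G$-orbits and invariant under the Hodge star. So the Hodge volume is the symplectic volume, and $g \colon N_y \to N_{gy}$ preserves it. Put
\[
\Omega = \{u_sg_a\bar u_b : s,a,b \in [0,1)\}, \qquad \cT(y,B) = \{h(y+v) : h \in \Omega,\ v \in B\}
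\]
for $B \subseteq N_y$. Here we keep only those $v$ for which $y+v$ exists, and rescale to unit area. We call $(h,v)$ the \emph{coordinates at $y$}. They are determined by the periods. If $B$ is the Hodge ball of radius $r$, we write $\cT(y,r)$ and call it a \emph{tube of radius $r$}.

The Hodge norm satisfies (\ref{eq:lip}), and a quasiconformal map distorts it by at most its dilatation. By Theorem \ref{theo:mw}, each $y$ is moved over a fixed compact set by some $g$ with $\|g\| \lesssim \sys(y)^{-1}$. This has two consequences. First, the AGY and Hodge norms on $N_y$ agree up to a factor $O(\sys(y)^{-C})$. Second, a set of points $h(y+v)$ with $h$ bounded and $\|v\|_y \leq c_0$ projects at most $O(\sys(y)^{-C})$-to-one to $\M$. Indeed, the period map is injective on such a set, and the mapping classes that identify two of its points act by integer matrices of norm $O(\sys(y)^{-2})$ at $gy$.

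\begin{lemma}
\label{lem:expand}
There is $c>0$ such that, if $\sys(z) \geq e^{-c\tau}$ and $v \in N_z$, then $|g_\tau u_sv|_{g_\tau u_sz} \geq e^{c\tau}|v|_z$ for all $s \in [-1,1]$ outside a set of measure $O(e^{-c\tau})$.
\end{lemma}

\begin{proof}
This is the argument of \cite{EMM15}. Along $g_t$, the logarithmic derivative of the Hodge norm of a class in $W_z$ is less than $1$ in absolute value, uniformly on compact sets \cite{Fo02}. There are a compact set and $c'>0$ such that $g_tu_sz$ spends a definite proportion of the time $[0,\tau]$ in it, for all $s$ outside a set of measure $O(\sys(z)^{-C}e^{-c'\tau})$ \cite{A06, EMM15}. For these $s$, the real part $e^\tau(v_1+sv_2)$ of $g_\tau u_sv$ has norm $\gtrsim e^{c''\tau}|v_1+sv_2|_z$, with $c''>0$. Finally, $|v_1+sv_2|_z \geq e^{-c\tau}|v|_z$ outside a set of measure $O(e^{-c\tau})$. Take $c$ small.
\end{proof}

\subsection*{Positive dimension.} Jensen's inequality shows that concentration on tubes cannot grow under the geodesic flow. As nearby $G$-orbits repel, any concentration must then come from concentration on much thinner tubes in the past.

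\begin{proposition}
\label{prop:pos}
There is $\alpha>0$ such that, for each compact $K$, we have $\nu(\cT(y,r)) \lesssim r^\alpha$ for all $\nu \in \cC$, all $y$ over $K$, and all small $r$.
\end{proposition}

\begin{proof}
Let $\chi(m) = m/(1+m)$. It is increasing and $1$-Lipschitz, and $\Phi(m) = m\chi(m)$ is convex. Choose $z$ according to $\nu$ and, independently, $h \in \Omega$ according to normalized Haar measure. Put $w = h^{-1}z$ and
\[
Q(r,\nu) := \Ex\,\chi(\nu(\cT(w,r))), \qquad Q(r) := \sup_{\nu \in \cC}Q(r,\nu).
\]
Splitting $\Omega$ into small pieces shows that $\nu(\cT(y,r))^2 \lesssim Q(Cr)$ for $y$ over $K$. So it suffices to show that $Q$ decays polynomially.

First, $Q(r) \to 0$ as $r \to 0$. Otherwise, by compactness, some $\nu \in \cC$ would charge a $G$-orbit. On a quotient of $G$ by a discrete subgroup, an ergodic horocycle invariant probability measure is periodic or $G$-invariant \cite{R92}. So $\nu$ would charge surfaces with horizontal saddle connections or a closed $G$-orbit, and would not be tame. It is now enough to find $\delta,\delta'>0$ such that
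\begin{equation}
\label{eq:rec}
Q(r^{1+\delta}) \leq Q(r^{1+2\delta})+O(r^{\delta'}),
\end{equation}
because we can iterate this inequality and sum the errors.

Fix a small $\theta>0$ and let $\delta = c\theta/3$, with $c$ as in Lemma \ref{lem:expand}. Put $k = e^{2\tau} = \lceil r^{-2\theta}\rceil$ and $\nu' = g_{-\tau}\nu$. Let $\gamma_j = \bar u_{-j/k}g_\tau$ for $0 \leq j<k$. For $g \in \{1,\gamma_0,\dots,\gamma_{k-1}\}$ define
\[
B_y^g = \{v \in N_y : |gv|_{gy} \leq r\}, \qquad
I(\nu,g) = r^{-n}\int_{\{\sys(gy) \geq r^\theta\}}\Phi\big(\nu(\cT(y,B_y^g))\big)\,d\mu(y),
\]
the integral being over $\M$. We have $g_{-\tau}u_sg_a\bar u_{(j+b)/k} = u_{s/k}g_a\bar u_b\gamma_j^{-1}$. Splitting $\Omega$ into $k$ pieces accordingly and using the horocycle invariance of $\nu'$, we get the exact identity
\begin{equation}
\label{eq:split}
\nu(\cT(y,r)) = \frac1k\sum_j\nu'\big(\cT(y_j,B^{\gamma_j}_{y_j})\big), \qquad y_j = \gamma_j^{-1}y.
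\end{equation}
Jensen's inequality and the invariance of $\mu$ give
\begin{equation}
\label{eq:jensen}
I(\nu,1) \leq \frac1k\sum_jI(\nu',\gamma_j).
\end{equation}

We now compare $I$ with $Q$. Write $I(\nu,g)$ as the integral of $r^{-n}\chi(\nu(\cT(y,B^g_y)))$ against $d\mu(y)\,d\nu(z)$, over the pairs with $z \in \cT(y,B_y^g)$, and integrate over $y$ first. Parametrize $y$ as the rescaling of $w+v$, with $w = h^{-1}z$ and $v \in N_z$. Then $d\mu$ is a fixed multiple of $(1+O(|v|^2))\,dh\,dv$. The axes of the ellipsoids $B^g$ lie between $r^{1+3\theta}$ and $r^{1-3\theta}$. On these scales, a point with coordinates $(h_1,v_1)$ at $z$ has coordinates $(h_1h,h^{-1}v_1-v)$ at $y$, up to errors $O(r^{2-6\theta})$. The Hodge norms at $gy$ and $gw$ agree up to a factor $1+O(r^{1-C\theta})$. For small $\theta$, these errors affect membership of a given point in the tube only for a proportion $O(r^{1/2})$ of the pairs $(h,v)$. By (\ref{eq:tail}) we may discard all $z$ with $\sys(z)<r^{\delta_1}$, for any fixed small $\delta_1>0$. So, with a constant $c_*>0$ independent of $\nu$, $g$, and $r$,
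\[
c_*I(\nu,g) = \Ex\,\chi\big(\nu(\cT(y,B_y^g))\big)+O(r^{a\delta_1}),
\]
where $z$ and $h$ are as before and $v$ is uniform in $B_w^g$. For small $\delta_1$, all the tubes that occur for a given remaining $z$ lie in a set of mass $O(r^{-\delta/2})$. Fix a point of this set, with coordinates $(h_1,v_1)$ at $z$, and consider probabilities over $(h,v)$.

Let $g=1$. The probability that the point lies in $\cT(w,r^{1+\delta})$ but not in $\cT(y,r)$ is $O(r^\delta)$. Integrating over the point and using the properties of $\chi$, we get
\[
Q(r^{1+\delta},\nu) \leq c_*I(\nu,1)+O(r^{\delta'}).
\]
Let $g = \gamma_j$. Suppose the point lies in $\cT(y,B_y^g)$ but not in $\cT(w,r^{1+2\delta})$. Outside an event of probability $O(r^{1/2})$, this forces $|v_1|_z \gtrsim r^{1+2\delta}$ and $|gh^{-1}v_1|_{gw} \lesssim r$. For $h = u_sg_a\bar u_b$, the element $gh^{-1}$ is a bounded element times $g_\tau u_{-s}$. By Lemma \ref{lem:expand} the probability is $O(r^\delta)$. Hence
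\[
c_*I(\nu',\gamma_j) \leq Q(r^{1+2\delta},\nu')+O(r^{\delta'}).
\]
Together with (\ref{eq:jensen}), the last two inequalities prove (\ref{eq:rec}).
\end{proof}

\subsection*{A Gaussian energy.} Let $\eta \neq 0$ be a measure with bounded, compactly supported density on an $n$-dimensional real vector space. Let $\epsilon \in (0,1)$ and $\alpha \in (0,n)$. Given a Euclidean norm $|\cdot|$, with volume element $d\zeta$, put
\[
P(\zeta) = \int e^{-|v-\zeta|^2/2}\,d\eta(v), \quad F(|\cdot|) = \int P^{1+\epsilon}\,d\zeta, \quad \cE(|\cdot|) = \int_\R e^{\epsilon\alpha l}F(e^l|\cdot|)\,dl.
\]
The energy $\cE$ is finite, and $\Psi := -\log\cE$ satisfies
\begin{equation}
\label{eq:hom}
\Psi(e^l|\cdot|) = \Psi(|\cdot|)+\epsilon\alpha l.
\end{equation}
After normalization, the integrand of $\cE$ is a probability measure on the pairs $(l,\zeta)$. Until Proposition \ref{prop:drift}, expectations refer to this measure. To a pair $(l,\zeta)$ attach the probability measure $\pi$ obtained by pushing $\eta$ forward by $v \mapsto \xi = e^l(v-\zeta)$, weighting by $e^{-|\xi|^2/2}$, and normalizing. Let $M$ be the covariance operator of $\pi$. Bounding $P$ by the corresponding function for the norm $|\cdot|/\sqrt2$ gives
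\begin{equation}
\label{eq:moment}
\Ex\int e^{|\xi|^2/4}\,d\pi(\xi) \leq 2^{n/2}\,\cE(|\cdot|/\sqrt2)/\cE(|\cdot|) \leq 2^n.
\end{equation}

\begin{lemma}
\label{lem:hess}
We have $\Ex\tr M = \alpha$. For a symmetric operator $A$, the derivatives at $\theta=0$ of $\Psi(|e^{\theta A}\cdot|)$ satisfy $\Psi' = \epsilon\,\Ex\tr(AM)$ and
\[
\Psi'' \geq \frac\epsilon2\,\Ex\|[A,M]\|^2+\epsilon^2R(A)-O(\epsilon^3\|A\|^2).
\]
Here $\|\cdot\|$ is the Hilbert--Schmidt norm, the constant depends only on $n$, and
\[
R(A) := \Cov(\tr(A^2M),\tr M)-\Var(\tr(AM)).
\]
\end{lemma}

\begin{proof}
Let $A = \mathrm{diag}(a_i)$ and consider the norms $(\sum e^{2\theta_i}v_i^2)^{1/2}$. Write $\partial_i$ for $\partial/\partial\theta_i$, and use subscripts for derivatives in $\zeta$. In the fixed coordinates, $\widetilde P = e^{\sum\theta_i}P$ solves $\partial_i\widetilde P = -e^{-2\theta_i}\widetilde P_{ii}$. We have $F = e^{-\epsilon\sum\theta_i}\widetilde F$, where $\widetilde F = \int\widetilde P^{1+\epsilon}$. At $\theta=0$ put $\lambda = \log P$ and $\langle X\rangle = \int XP^{1+\epsilon}$. Then $\nabla\lambda$ is the mean of $\pi$, and $M = 1+\nabla^2\lambda$.

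Integration by parts gives $\langle X_i\rangle = -(1+\epsilon)\langle\lambda_iX\rangle$. So $\partial_i\widetilde F = -\epsilon\langle\lambda_{ii}\rangle$, and $\partial_iF = -\epsilon\langle M_{ii}\rangle$. This gives the formula for $\Psi'$ and, by (\ref{eq:hom}), $\Ex\tr M = \alpha$. For $i \neq j$, using $\int P^\epsilon P_{iijj} = \int(P^\epsilon)_{ij}P_{ij}$,
\[
\partial_i\partial_j\widetilde F = \epsilon(1+\epsilon)\big\langle(\lambda_{ii}+\lambda_i^2)(\lambda_{jj}+\lambda_j^2)+(\lambda_{ij}+\epsilon\lambda_i\lambda_j)(\lambda_{ij}+\lambda_i\lambda_j)\big\rangle.
\]
Integration by parts also gives
\begin{gather*}
\langle\lambda_{ii}\lambda_j^2\rangle = \langle\lambda_{jj}\lambda_i^2\rangle = -2\langle\lambda_{ij}\lambda_i\lambda_j\rangle-(1+\epsilon)\langle\lambda_i^2\lambda_j^2\rangle, \\
\langle\lambda_{ii}\lambda_{jj}-\lambda_{ij}^2\rangle = (1+\epsilon)\langle\lambda_{ij}\lambda_i\lambda_j-\lambda_{jj}\lambda_i^2\rangle.
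\end{gather*}
Substituting and returning to $F$, we obtain
\[
\partial_i\partial_jF = \epsilon^2\langle M_{ii}M_{jj}\rangle+\epsilon(2+\epsilon)\langle M_{ij}^2\rangle+\epsilon^2(1+\epsilon)\langle M_{ij}\lambda_i\lambda_j\rangle.
\]
Integrate over $l$, and bound the last term using (\ref{eq:moment}) and the Cauchy--Schwarz inequality. This yields
\[
-\partial_i\partial_j\Psi \geq \epsilon\,\Ex M_{ij}^2+\epsilon^2\Cov(M_{ii},M_{jj})-O(\epsilon^3).
\]
By (\ref{eq:hom}) the rows of the matrix $(\partial_i\partial_j\Psi)$ sum to zero. Hence $\Psi'' = -\sum_{i<j}(a_i-a_j)^2\partial_i\partial_j\Psi$, and the lemma follows.
\end{proof}

\subsection*{The energy along a Teichm\"uller disk.} Let $\eta$ be a measure on $N_y$. Each $g \in G$ gives a norm $v \mapsto |gv|_{gy}$. So $\Psi$ becomes a function $\Psi(g)$ on the disk $\mathrm{SO}(2)\backslash G$, whose metric we normalize so that $g_t$ has unit speed. The norm at $g$ is the tensor product of the norm $|g\cdot|$ on $\R^2$ and the Hodge norm on $W_y$. The latter is given by a holomorphic map to Siegel space. Siegel space is totally geodesic in the symmetric space of Euclidean norms, and tensor products of geodesics are geodesics. So our family of norms is a harmonic map.

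Its derivative in a unit direction is $A = a \otimes 1+1 \otimes B$. Here $a$ is an arbitrary reflection of $\R^2$, and $B$ is symmetric and traceless, with eigenvalues in $(-1,1)$ by \cite{Fo02}. Let $A_1,A_2$ correspond to orthonormal directions, and put
\[
\Theta = \Ex\|[A_1,M]\|^2+\Ex\|[A_2,M]\|^2, \qquad R = R(A_1)+R(A_2).
\]
By (\ref{eq:moment}) these functions on the disk are bounded in terms of $n$. By Lemma \ref{lem:hess} and harmonicity, $\Psi$ is uniformly Lipschitz and
\begin{equation}
\label{eq:lap}
\Delta\Psi \geq \tfrac\epsilon2\,\Theta+\epsilon^2R-O(\epsilon^3).
\end{equation}

Call $y$ \emph{reducible} if some subspace $0 \neq W' \subsetneq W_y$ is preserved by all the operators $B$ at all points of the disk. By analyticity it suffices to check this on the unit ball $\mathbf{D}$ around the identity, so the reducible points form a closed set. This set has measure zero. Indeed, the orthogonal projection to such a $W'$ is constant and self-adjoint along the disk. The endomorphisms of $W_y$ that are self-adjoint along the whole disk form a measurable invariant subbundle, on which $\tr(X^2)$ is positive definite. By Eskin, Filip, and Wright \cite{EFW18}, the algebraic hull of the bundle $W$ is the full symplectic group. This group acts trivially on any representation with an invariant positive definite form, so the subbundle consists of scalars almost everywhere.

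\begin{lemma}
\label{lem:rigid}
Let $K$ be a compact set with no reducible points and let $\alpha_0 \in (0,1)$. There is $\delta>0$ such that, for all $y$ over $K$, all $\alpha \in [\alpha_0,n-\alpha_0]$, and all $\epsilon$ and $\eta$, the bound $\int_{\mathbf{D}}\Theta \leq \delta$ implies $R \geq \alpha_0$ at the center of $\mathbf{D}$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\delta \to 0$. By (\ref{eq:moment}) we may assume that $y$, $\alpha$, $\epsilon$, and the law of the random measure $\pi$ at the center all converge, together with the moments of $M$.

Put $\eta' = e^{|\xi|^2/2}\pi$. For $g \in \mathbf{D}$, let $|\cdot|'$ be $20$ times the norm at $g$, so that $|\cdot|' \geq 2|\cdot|$. Define
\[
P'(\zeta) = \int e^{-|\xi-\zeta|'^2/2}\,d\eta'(\xi), \qquad M' = 1+\nabla^2\log P',
\]
with the Hessian taken for the norm $|\cdot|'$. Both depend continuously on $\pi$. Before the limit, a translation in the integral defining $\cE$ shows that, for each $\zeta$,
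\[
\Ex\big[P'(\zeta)^{1+\epsilon}\,\|[A_j,M'(\zeta)]\|^2\big] \lesssim \Theta(g).
\]
By Fatou's lemma, in the limit $M'(\zeta)$ almost surely commutes with every $A$, for all $\zeta$ and all $g \in \mathbf{D}$.

We now argue as in the Kac--Bernstein characterization of Gaussians. The positive eigenspaces of $A$ add up to $e \otimes W_y$, where $e$ is the line fixed by $a$. So $M'$ preserves $e \otimes W_y$ for every line $e$, which means $M' = 1 \otimes M''$. In orthonormal coordinates $\zeta = (\zeta_1,\zeta_2)$, the function $\log P'$ is therefore the sum of a function of $\zeta_1$ and a function of $\zeta_2$, and their Hessians are equal. So it is quadratic, and $e^{-|\xi|'^2/2}\eta'$ is a possibly degenerate Gaussian.

Thus $\eta'$ has a density of the form $e^{Q+\text{affine}}$ on a translate of a subspace $\R^2 \otimes W'$. For every $g \in \mathbf{D}$, the quadratic form $Q$ is the tensor product of $|g\cdot|^2$ with a form on $W'$. Varying $g$ shows that $Q=0$. Then $M''$ is the orthogonal projection to $W'$, and it commutes with every $B$. Since $y$ is not reducible, $W'$ is $0$ or $W_y$.

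It follows that in the limit $M$ is $0$ or the identity, the latter with probability $\alpha/n$. As $\tr A=0$ and $\tr A^2 \geq n$, we get $R(A) \geq \alpha(n-\alpha)>\alpha_0$. This is a contradiction.
\end{proof}

\begin{proposition}
\label{prop:drift}
For each $\alpha_0 \in (0,1)$ there are $\epsilon>0$ and a bounded Lipschitz function $\psi$ on $\M$, with $\mu(\psi)>0$, such that
\[
\Psi(g_\tau u_s)-\Psi(1) \geq \int_0^\tau\psi(g_tu_sy)\,dt
\]
for all $s \in [0,1]$ outside a set whose measure tends to $0$ as $\tau \to \infty$. The convergence is uniform in $y$, $\eta$, and $\alpha \in [\alpha_0,n-\alpha_0]$.
\end{proposition}

\begin{proof}
Let $C_0$ bound $|R|$. Choose a Lipschitz function $\psi_0$ with values in $[-C_0,\alpha_0]$ and $\mu(\psi_0)>\alpha_0/2$, equal to $-C_0$ outside a compact set with no reducible points. Let $\overline\Theta(g)$ be the integral of $\Theta$ over the unit ball around $g$. Lemma \ref{lem:rigid} gives $R(g) \geq \psi_0(gy)-C_1\overline\Theta(g)$, with $C_1$ independent of $\epsilon$.

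In the coordinates $g_tu_s$ we have $\Delta = \partial_t^2+2\partial_t+4e^{-4t}\partial_s^2$. Integrate (\ref{eq:lap}) against $ds\,dt$ over $[0,1] \times [0,\tau_0]$. The density of $ds\,dt$ with respect to area varies by a bounded factor on unit balls, and $\Theta$ is bounded. So $\iint\overline\Theta \lesssim \iint\Theta+1$. For small $\epsilon$, the term $\frac\epsilon2\Theta$ therefore absorbs $C_1\epsilon^2\overline\Theta$, and the error $O(\epsilon^3)$ is at most $\epsilon^2\alpha_0/2$. Put $\psi_1 = \frac12\epsilon^2(\psi_0-\alpha_0/2)$. Since $\Psi$ is Lipschitz, we obtain
\[
\int_0^1\Big(\Psi(g_{\tau_0}u_s)-\Psi(u_s)-\int_0^{\tau_0}\psi_1(g_tu_sy)\,dt\Big)\,ds \geq -C_2,
\]
with $C_2$ independent of $\tau_0$.

Take $e^{2\tau_0}$ to be an integer, and let $X_m(s)$ be the same integrand for the time interval $[m\tau_0,(m+1)\tau_0]$. By a change of base point, $X_m$ has mean at least $-C_2$ on each interval of the grid of mesh $e^{-2m\tau_0}$. It has oscillation $O(1)$ on the intervals of the next grid, and size $O(\tau_0)$. By the weak law of large numbers for martingale differences, $\sum_{m<\tau/\tau_0}X_m \geq -O(\tau/\tau_0)$ with probability tending to $1$. Take $\tau_0$ large and $\psi = \psi_1-\mu(\psi_1)/2$.
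\end{proof}

\subsection*{Full dimension.} Call $\alpha$ \emph{admissible} if, for every compact $K$, the $\nu$-measure of any union of $r^{-\alpha}$ tubes of radius $r$ centered over $K$ tends to $0$ as $r \to 0$, uniformly in the tubes and in $\nu \in \cC$.

\begin{proposition}
\label{prop:full}
Every $\alpha \in (0,n)$ is admissible.
\end{proposition}

\begin{proof}
Let $\alpha_*$ be the supremum of the admissible exponents. It is positive by Proposition \ref{prop:pos}. Suppose $\alpha_*<n$. Choose $\alpha_0$ with $\alpha_0<\alpha_*<n-\alpha_0$, and let $\epsilon$ and $\psi$ be as in Proposition \ref{prop:drift}. Put $c = \mu(\psi)/20$ and take any $\alpha \in (\alpha_0,\alpha_*)$. We show that every $\alpha'<\alpha+c/\epsilon$ is admissible. For $\alpha$ close to $\alpha_*$ this is a contradiction.

Let $k = e^{2\tau} = \lceil r^{-1/5}\rceil$ and $\nu' = g_{-\tau}\nu$. By uniform tightness we may restrict $\nu'$ to a fixed compact set, losing an arbitrarily small mass. Cover this set by tubes $\cT(y_i,r^{1/2})$ whose bounded enlargements have bounded overlap. Write each $h \in \Omega$ as a lower triangular matrix times $u_s$, with $s \in [0,1)$. This assigns a pair $(s,v)$ to each point of the $i$-th tube. Let $\eta_i$ be the distribution of $v$ under $\nu'$. By horocycle invariance, the distribution of $(s,v)$ is bounded by a constant times $ds \times \eta_i$. We discard two sets of total mass $o(1)$.

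First discard the points $v$ such that $\eta_i(B(v,\rho))>\rho^\alpha$ for some $\rho \in [r^2,r^{1/2}]$. Their mass is $o(1)$ by admissibility of an exponent in $(\alpha,\alpha_*)$, applied to boundedly many radii, each a power of $r$. Let $\eta_i'$ be the restriction of $\eta_i$ to the remaining points. Let $\cE_i$ be the energy of the convolution of $\eta_i'$ with the uniform probability measure on the ball of radius $r^2$. This convolution gives mass $O(\rho^\alpha)$ to balls of radius $\rho$, with a power saving outside $[r^2,r^{1/2}]$. Hence $\cE_i(1) \lesssim \log(1/r)\,|\eta_i|$, where $|\eta_i|$ is the total mass.

Next discard the values of $s$ for which $\cE_i(g_\tau u_s)>r^c\cE_i(1)$. Their mass is $o(1)$ by Proposition \ref{prop:drift} and (\ref{eq:birk}). Indeed, up to time $\tau$, the integral of $\psi$ along the geodesic of a point of the tube differs by $O(1)$ from its integral along $g_tu_sy_i$.

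Split $[0,1)$ into $k$ equal intervals. For each interval containing a remaining $s$, split $N_{y_i}$ into cubes of side $r$ for the norm at $g_\tau u_s$. The function $F(e^l|\cdot|)$ decreases with $l$, and the convolution is negligible at this scale. So
\[
\sum_{\text{cubes}}\eta_i'(\text{cube})^{1+\epsilon} \lesssim r^{\epsilon\alpha}\cE_i(g_\tau u_s) \lesssim r^{\epsilon\alpha+c}\log(1/r)\,|\eta_i|.
\]
Call the product of an interval and a cube a \emph{cell}. Summing over all intervals and tubes, the remaining masses of the cells satisfy
\[
\sum_{\text{cells}}\mathrm{mass}^{1+\epsilon} \lesssim k^{-\epsilon}r^{\epsilon\alpha+c}\log(1/r).
\]

As in (\ref{eq:split}), the image under $g_{-\tau}$ of a tube of radius $r$ consists of $k$ pieces of bounded diameter and transverse size $O(kr)$. Each piece meets boundedly many of the tubes $\cT(y_i,r^{1/2})$. On each piece $s$ varies by $O(1/k)$, and $v$ varies by $O(r)$ in the norm at $g_\tau u_s$; the change of coordinates contributes only $O(k^2r^{3/2})$. So the image meets $O(k)$ cells. By H\"older's inequality, a union of $r^{-\alpha'}$ tubes has remaining mass
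\[
\lesssim \big((kr^{-\alpha'})^\epsilon\,k^{-\epsilon}r^{\epsilon\alpha+c}\log(1/r)\big)^{1/(1+\epsilon)},
\]
which tends to $0$.
\end{proof}

\subsection*{Proofs of the main results.} It remains to apply the spectral gap.

\begin{proof}[Proof of Theorem \ref{theo:tame}]
Let $\nu \in \cC$, let $f \in C_c(\M)$ be Lipschitz, and let $F_t$ be as in \S 3. By horocycle invariance,
\[
\nu(f)-\mu(f) = \int F_t\,d(g_{-t}\nu).
\]
Fix $\epsilon>0$ and a compact set $K$, and put $r = e^{-3t}$. By Theorem \ref{theo:ld}, the set $\{|F_t|>\epsilon\}$ has measure $O(e^{-t})$. Suppose $y$ lies over $K$ and $|F_t(y)|>2\epsilon$. By (\ref{eq:lip}) and (\ref{eq:equi}), for large $t$ that set contains all $h(y+v)$ with $|v|_y \leq r$ and $h$ in a fixed neighborhood of $1$. So $K \cap \{|F_t|>2\epsilon\}$ is covered by $O(e^{-t}r^{-n}) = O(r^{-(n-1/3)})$ tubes of radius $r$. By Proposition \ref{prop:full}, its measure under $g_{-t}\nu$ tends to $0$. As $\epsilon$ and $K$ are arbitrary and $\cC$ is uniformly tight, $\nu(f) = \mu(f)$.
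\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The lower bounds are in Proposition \ref{prop:lower}. Proposition \ref{prop:half} gives the upper bound in (2) and the rank one case of (1). If $\M$ has no rel, Theorem \ref{theo:tame} gives $E(\M) = E_0(\M)$, and Theorem \ref{theo:wild} applies. Finally, $\mu$ has full support, so every proper closed invariant set lies in $E(\M)$.
\end{proof}

\subsection*{Further remarks.} The result announced by Solan \cite[Theorem 1.2]{S26} includes the following statement, for $\M$ with simple Lyapunov spectrum. If $\nu \neq \mu$ is an ergodic horocycle invariant probability measure on $\M$, not supported on a smaller subvariety, then $g_{-t}\nu$ converges as $t \to \infty$ to zero or to the affine measure of a smaller subvariety. Simplicity is known for strata of Abelian differentials \cite{AV07}, and is announced for all $\M$ in \cite[Theorem 1.3]{S26}.

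Whenever this statement holds, $\dimH E(\M) = \beta-1$. Indeed, let $\nu$ be tame. For each $\N$, tightness and Fatou's lemma show that the ergodic components of $\nu$ whose backward pushes leave every compact subset of $\M \setminus \N$ have total weight zero. There are countably many $\N$, so $\nu = \mu$. Thus $E(\M) = E_0(\M)$, and Theorem \ref{theo:wild} applies.

\end{document}
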